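# Boundary values of homeomorphisms with $p$-integrable or exponentially integrable distortion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1<p<\infty$. We prove that a circle homeomorphism $h$ extends to a homeomorphism of the disk with distortion in $L^p$ if and only if $\iint\big|\log|h(x)-h(y)|\big|^p\,dx\,dy<\infty$. A characterization was previously known for $p=1$ and $p=\infty$. We also characterize the boundary values of David homeomorphisms by a dyadic Hardy inequality, and show that each of them has an extension with distortion $O(\log\frac{e}{1-|z|})$. As an application, we determine when the Riemann map of an arbitrary Jordan domain extends to the plane in either class.

## 1. Introduction

Throughout, $h$ is an orientation-preserving homeomorphism of $\mathbb T=\partial\mathbb D$. An *extension* of $h$ is a self-homeomorphism $F$ of $\overline{\mathbb D}$ with $F|_{\mathbb T}=h$ that has finite distortion in $\mathbb D$. This means that $F\in W^{1,1}_{\rm loc}(\mathbb D)$ and $|DF|^2\le KJ_F$ a.e. for a finite measurable function $K\ge1$. The least such function is $K_F$. The extension is a *David extension* if $e^{\lambda K_F}\in L^1(\mathbb D)$ for some $\lambda>0$.

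We determine which $h$ have an extension with $K_F\in L^p$, and which have a David extension.

### Previous results

Let $\eta$ be a lift of $h$, so that $h(e^{2\pi ix})=e^{2\pi i\eta(x)}$. For $0\le x\le1$ and $0<t<1/4$, let $\rho_h(x,t)$ be the larger of
$$\frac{\eta(x+t)-\eta(x)}{\eta(x)-\eta(x-t)}$$
and its reciprocal.

* Beurling and Ahlfors [BA] proved that $h$ has a quasiconformal extension if and only if $\rho_h$ is bounded.
* Astala, Iwaniec, Martin and Onninen [AIMO, Theorem 11.1] proved that $h$ has an extension with $K_F\in L^1$ if and only if $\log|h(x)-h(y)|\in L^1(\mathbb T^2)$.
* Zakeri [Za], building on Chen, Chen and He [CCH], proved that $\sup_x\rho_h(x,t)=O(\log\frac1t)$ is sufficient for a David extension. The known necessary condition is much weaker: $\sup_x\rho_h(x,t)=O(t^{-\alpha})$ for some $\alpha$.
* Karafyllia and Ntalampekos [KN] proved that $\rho_h\in L^p$ suffices for $K_F\in L^p$, and that $e^{\lambda\rho_h}\in L^1$ suffices for a David extension. They noted that, among these classes, a characterization was known only for $p=1$. They asked whether their conditions are necessary [KN, Question 1.5].
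* Koski and Onninen [KO] showed that they are not. Indeed, $K_F\in L^p$ does not force $\log\rho_h\in L^q$ for any given $q>p$.

The characterizations in [KO] and [Zh] concern Sobolev norms of $F$ and $F^{-1}$. The recent work [MY] concerns integrability against hyperbolic area, which forces quasisymmetry. To my knowledge, both of our questions have remained open.

### Results

Arc length $|\cdot|$ and the measure $dx$ on $\mathbb T$ are scaled to have total mass $1$. We call $h$ *normalized* if it fixes the three cube roots of unity. This can always be arranged by postcomposing with a Möbius map, which does not change distortion.

**Theorem 1.** *Let $1<p<\infty$. The following are equivalent.*

1. *$h$ has an extension with $K_F\in L^p(\mathbb D)$.*
2. $\displaystyle D_p(h):=\int_{\mathbb T}\int_{\mathbb T}\log^p\frac4{|h(x)-h(y)|}\,dx\,dy<\infty.$
3. *$\log\rho_h\in L^p\big([0,1]\times(0,\frac14)\big)$.*

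*The extension can be taken locally quasiconformal. If $h$ is normalized, then $\inf_F\int_{\mathbb D}K_F^p$ is comparable to $D_p(h)$, with constants depending only on $p$.*

Let $\mathcal D_n$ be the set of closed dyadic arcs of length $2^{-n}$, and let $\mathcal D=\bigcup_{n\ge0}\mathcal D_n$. For $I\in\mathcal D_n$ write $n(I)=n$. Let $\lambda I$ be the concentric arc of length $\min(1,\lambda|I|)$. The *Whitney cell* of $I$ is
$$Q_I=\{r\xi:\ \xi\in I,\ |I|/2\le1-r\le|I|\}.$$
The *chain* of $I$ is the finite nonempty set
$$\mathcal C(I)=\{J\in\mathcal D:\ J\cap h(I)\ne\emptyset,\ \ |h(I)|\le|J|\le2|h(5I)|\}.$$

**Theorem 2.** *The following are equivalent.*

1. *$h$ has a David extension.*
2. *$h$ has an extension with $K_F(z)\le C\log\frac e{1-|z|}$ a.e., for some $C$.*
3. *There is $C$ such that, for all nonnegative numbers $(a_J)_{J\in\mathcal D}$,*
$$\sum_{I\in\mathcal D}\frac1{n(I)+1}\Big(\sum_{J\in\mathcal C(I)}a_J\Big)^2\le C\sum_{J\in\mathcal D}a_J^2.\tag{1}$$

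Section 7 shows that no upper bound on the ratios $|h(5I)|/|h(I)|$ can replace (1).

Theorem 2 follows from a more general result. A *gauge* is a nondecreasing function $\omega$ on the nonnegative integers such that
$$\omega(0)=1,\qquad \omega(n+k)\le(1+k)^2\omega(n),\qquad \sum_n\frac1{\omega(n)}=\infty.$$
Let $\mathcal H_\omega(h)\in[1,\infty]$ be the best constant in (1) when $n(I)+1$ is replaced by $\omega(n(I))$. Taking infima over all extensions, put
$$K_\omega(h)=\inf_F\sup_I\frac{\operatorname{ess\,sup}_{Q_I}K_F}{\omega(n(I))},\qquad 
\overline K_\omega(h)=\inf_F\sup_I\frac{\operatorname{avg}_{Q_I}K_F}{\omega(n(I))}.$$

**Theorem 3.** *For every gauge $\omega$, the quantities $\mathcal H_\omega(h)$, $K_\omega(h)$ and $\overline K_\omega(h)$ are all finite or all infinite. If $h$ is normalized, they are comparable with absolute constants.*

For $\omega\equiv1$, this determines the extremal quasiconformal dilatation of $h$ up to an absolute factor.

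**Corollary 4.** *Let $g$ map $\mathbb D$ conformally onto a bounded Jordan domain $\Omega$. Let $g_*$ be a conformal map between the exteriors that fixes $\infty$. Let $\mathrm{hm}$ be harmonic measure on $\partial\Omega$ seen from $\infty$.*

*(a) For $1<p<\infty$, $g$ extends to a homeomorphism of $\mathbb C$ of finite distortion with $K\in L^p_{\rm loc}$ if and only if*
$$\sum_{I\in\mathcal D}|I|^2\log^p\frac2{\mathrm{hm}(g(I))}<\infty.$$

*(b) It extends with $e^{\lambda K}\in L^1_{\rm loc}$ for some $\lambda>0$ if and only if $h=g_*^{-1}\circ g$ satisfies (1).*

Part (b) characterizes the *generalized quasidisks* surveyed in [GX] in terms of their weldings.

### Method

Xu [Xu] solved the problem in Corollary 4(a) for domains with one polynomial inward cusp. Xu stretches each dyadic cell onto a long thin cell, at a distortion comparable to the aspect ratio. The matching lower bound comes from pulling back a test function on each thin cell, applying Hölder's inequality, and summing.

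For a general $h$, the thin cell attached to $Q_I$ is $\bigcup_{J\in\mathcal C(I)}Q_J$. In the hyperbolic metric it has bounded width and length about $\#\mathcal C(I)$. These thin cells may overlap heavily, and the Hardy inequality measures the cost of the overlap.

Our lower bound, like Xu's, pulls back a test function (Section 3). For the upper bound, we use the chains to construct a length metric, and obtain a homeomorphism from it by duality (Section 4). This step uses Teichmüller's extremal problem with a variable dilatation bound (see [FS]) and the approximation by polygons of Reich and Strebel [RS]. We prove the version that we need. For $L^p$ distortion, compactness fails, and we replace it by a gluing construction (Section 6).

We use the basic theory of quasiconformal maps [Ah, LV] without comment. The notation $A\lesssim B$ means $A\le CB$ with an absolute constant $C$.

## 2. The dyadic form of the condition

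Put
$$L_I=\log_2\frac2{|h(I)|}\ge1,\qquad N_I=\#\mathcal C(I),\qquad E_p(h)=\sum_{I\in\mathcal D}|I|^2L_I^p.$$
Given numbers $a_J\ge0$, we always write $b_I=\sum_{J\in\mathcal C(I)}a_J$. Each permitted generation contributes between one and three arcs to $\mathcal C(I)$. Hence
$$\log_2\frac{|h(5I)|}{|h(I)|}\le N_I\le3L_I.\tag{2}$$

**Lemma 5.** *$D_p(h)$ and $E_p(h)$ are comparable, with constants depending only on $p$. They are finite if and only if $\log\rho_h\in L^p$.*

*Proof.* If $x,y\in I$, then $\log(4/|h(x)-h(y)|)\gtrsim L_I$. Let $I_-$ and $I_+$ be the two halves of $I$. The sets $I_-\times I_+$ are essentially disjoint and have measure $|I|^2/4$. Thus $E_p\le C_pD_p$.

Conversely, suppose that the arc distance between $x$ and $y$ lies in $[2^{1-n},2^{2-n})$. Each of the two arcs between them contains some $I\in\mathcal D_n$ within distance $2^{-n}$ of $x$. Take $I$ in the arc with the shorter image. Then $|h(x)-h(y)|\ge4|h(I)|$ and $x,y\in11I$. Therefore $D_p\le121E_p$.

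Finally, put $\Lambda(x,t)=-\log(\eta(x+t)-\eta(x))$. Then $D_p(h)<\infty$ if and only if $\Lambda\in L^p([0,1]\times(0,\frac12))$. We have
$$\log\rho_h(x,t)\le\Lambda(x,t)+\Lambda(x-t,t),\qquad \Lambda(x,t)\le\Lambda(x,2t)+\log\big(1+\rho_h(x+t,t)\big).$$
The first inequality gives one implication. For the other, take $L^p$ norms in the second inequality over $\varepsilon<t<1/4$. The norm of $\Lambda(x,2t)$ there is at most $2^{-1/p}$ times that of $\Lambda$, plus a constant independent of $\varepsilon$. Absorb this term and let $\varepsilon\to0$. ∎

## 3. Lower bounds for the distortion

In this section $F$ is a self-homeomorphism of $\overline{\mathbb D}$ with boundary values $h$. We require finite distortion only in $\mathbb A=\{1/2<|z|<1\}$, and we assume $K_F\in L^1(\mathbb A)$.

Fix $n_0\ge5$ such that $|h(7I)|\le2/3$ whenever $n(I)\ge n_0$. If $h$ is normalized, $n_0=5$ works. Put
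$$S_I=\{r\xi:\ \xi\in7I,\ 0<1-r\le|I|\},$$
and let $M$ be the uncentered Hardy–Littlewood maximal operator in the plane.

**Lemma 6.** *For each finitely supported family $a_J\ge0$ there is a function $v\ge0$ on $\mathbb A$ such that*
$$\int_{\mathbb A} v^2\lesssim\sum_Ja_J^2,\qquad b_I\lesssim\frac1{|I|}\int_{S_I}vK_F^{1/2}\quad\text{whenever }n(I)\ge n_0.$$

*Proof.* Let $B_J$ be the disk of radius $11|J|$ centered at the midpoint of $J$. Put $\psi=\sum_Ja_J|J|^{-1}\mathbf 1_{B_J}$. The cell $Q_J$ lies in $B_J$ and has comparable area. So for $u\ge0$,
$$\int\psi u\lesssim\sum_J\frac{a_J}{|J|}\int_{Q_J}Mu\lesssim\Big(\sum_Ja_J^2\Big)^{1/2}\|u\|_2.$$
Thus $\int\psi^2\lesssim\sum a_J^2$. By the area inequality, $v=(\psi\circ F)J_F^{1/2}$ satisfies the first estimate.

Let $n(I)\ge n_0$, $\xi\in I$ and $|I|/2\le s\le|I|$. Put $\xi_\pm=\xi e^{\pm6\pi i|I|}$. Let $\Gamma\subset\overline{S_I}$ consist of the three radial segments of length $s$ ending at $\xi_-,\xi,\xi_+$, together with the arc of $\{|z|=1-s\}$ joining their inner ends.

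The arc from $\xi_-$ to $\xi_+$ contains $5I$ and lies in $7I$. By the choice of $n_0$,
$$\operatorname{diam}F(\Gamma)\ge|h(\xi_+)-h(\xi_-)|\ge2|h(5I)|.$$
For $J\in\mathcal C(I)$, the point $h(\xi)\in F(\Gamma)$ is within $3\pi|J|<10|J|$ of the center of $B_J$. The continuum $F(\Gamma)$ has diameter at least $|J|$, so it has length at least $|J|/2$ inside $B_J$.

The map $F$ is locally absolutely continuous on almost all radii and circles in $\mathbb A$. Hence, for a.e. $(\xi,s)$,
$$\frac{b_I}2\le\int_\Gamma(\psi\circ F)|DF|\,|dz|=\int_\Gamma vK_F^{1/2}\,|dz|.$$
Averaging over $\xi$ and $s$ gives the second estimate. ∎

Taking $a=\mathbf 1_{\mathcal C(I)}$ and using Cauchy–Schwarz, we obtain
$$N_I\lesssim|I|^{-2}\int_{S_I}K_F\qquad(n(I)\ge n_0).\tag{3}$$

Some $I\in\mathcal D_{n_0}$ has $L_I\le n_0+1$. By (2), $L_I\le L_{I'}+N_I$ whenever $I'\subset5I$. Going around the circle in generation $n_0$ and using (3), we get
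$$L_I\le C(n_0)\int_{\mathbb A}K_F\qquad(n(I)\le n_0).\tag{4}$$

**Proposition 7.**

*(a) For $1<p<\infty$, we have $E_p(h)\le C(p,n_0)\int_{\mathbb A}K_F^p$.*

*(b) If $\omega$ is a gauge and $\operatorname{avg}_{Q_I}K_F\le\kappa\,\omega(n(I))$ whenever $n(I)\ge1$, then $\mathcal H_\omega(h)\le C(n_0)\kappa$.*

*Proof.* (a) Put
$$e_n^p=\sum_{I\in\mathcal D_n}|I|^2L_I^p,\qquad d_n^p=\sum_{I\in\mathcal D_n}|I|^2N_I^p.$$
By (3), $N_I\lesssim M(K_F\mathbf 1_{\mathbb A})$ on $Q_I$ when $n(I)\ge n_0$. Thus $\sum_{n\ge n_0}d_n^p\le C_p\int_{\mathbb A}K_F^p$.

If $I'$ is the parent of $I$, then $L_I\le L_{I'}+N_I$. Hence $e_n\le2^{-1/p}e_{n-1}+d_n$. Iterate this down to $n_0$, apply Young's convolution inequality, and use (4) for the generations $n\le n_0$.

(b) It suffices to consider finitely supported $a$. Let $n(I)=n\ge n_0$, and let $S_{I,k}$ be the union of the $7\cdot2^k$ cells of generation $n+k$ in $S_I$. Then
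$$\int_{S_{I,k}}K_F\lesssim\kappa\,2^{-k}(1+k)^2\omega(n)|I|^2.$$
Lemma 6 and Cauchy–Schwarz give
$$\frac{b_I}{\sqrt{\omega(n)}}\lesssim\sqrt\kappa\,\sum_{k\ge0}2^{-k/2}(1+k)\Big(\int_{S_{I,k}}v^2\Big)^{1/2}.$$
For fixed $k$, almost every point lies in at most seven of the sets $S_{I,k}$. By Minkowski's inequality,
$$\sum_{n(I)\ge n_0}\frac{b_I^2}{\omega(n(I))}\lesssim\kappa\sum_Ja_J^2.$$

For the finitely many remaining $I$, use $b_I^2\le N_I\sum a_J^2$, together with (2), (4) and $\int_{\mathbb A}K_F\lesssim\kappa$. ∎

## 4. From a Hardy inequality to a homeomorphism

Write $I\sim I'$ if $Q_I\cap Q_{I'}\ne\emptyset$; this includes $I'=I$. In that case $I\cap I'\ne\emptyset$ and $I'\subset5I$. Each $I$ has boundedly many such neighbors. Fix an absolute constant $c>0$ such that, for $z\in Q_I$, the closed disk $\overline B(z,c|I|)$ lies in $\mathbb D$ and meets only cells $Q_{I'}$ with $I'\sim I$.

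**Proposition 8.** *Let $1\le w_I\le C_0\,\omega(n(I))$ for some gauge $\omega$ and some constant $C_0$. Suppose that $H\ge1$ and*
$$\sum_I\frac{b_I^2}{w_I}\le H\sum_Ja_J^2\qquad\text{for all }a_J\ge0.\tag{5}$$
*Define $W$ on the interior of each $Q_I$ by $W=\max\{w_{I''}:I''\sim I'\sim I\text{ for some }I'\}$. Then $h$ has a locally quasiconformal extension with $K_F\lesssim HW$ a.e.*

The implied constant is absolute. In particular, it does not depend on $C_0$ or $\omega$.

Let $X\subset\mathbb T$ be a finite set with at least four points, and let $t\ge2$. Let $\mathcal F(X,t)$ be the set of self-homeomorphisms $F$ of $\overline{\mathbb D}$ that are locally quasiconformal in $\mathbb D$ and satisfy
$$F|_X=h|_X,\qquad K_F\le tW\quad\text{a.e.}$$
For large $t$ this set is nonempty, since it contains the radial extension of a piecewise linear circle map. We will show that it is nonempty for some $t\lesssim H$.

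### Step 1. The set $\mathcal F(X,t)$ is compact under uniform convergence

In this step, constants may depend on $C_0$ and $t$. Fix $z_0\in\overline{\mathbb D}$. The cells of generation $j+k$ meet $B(z_0,2^{-j})$ in area $O(4^{-j}2^{-k})$. The growth condition on $\omega$ therefore gives
$$\int_{\mathbb D\cap B(z_0,2^{-j})}W\le C4^{-j}\omega(j).$$

Let $F\in\mathcal F(X,t)$, and let $\ell(r)$ be the length of $F(\mathbb D\cap\partial B(z_0,r))$. Put $R_j=\{z\in\mathbb D:2^{-j-1}<|z-z_0|<2^{-j}\}$. Applying Cauchy–Schwarz to $\int_{R_j}|DF|$ gives
$$\inf_{2^{-j-1}<r<2^{-j}}\ell(r)^2\le C\omega(j)\operatorname{area}F(R_j).$$
The areas sum to at most $\pi$. Hence
$$\inf_{2^{-j_2-1}<r<2^{-j_1}}\ell(r)^2\le C\Big(\sum_{j=j_1}^{j_2}\frac1{\omega(j)}\Big)^{-1}.$$
The right side tends to $0$ as $j_2\to\infty$, uniformly in $F$ and $z_0$.

For large $j_1$, the circle or crosscut $\mathbb D\cap\partial B(z_0,r)$ cuts off at most one point of $X$. The other points of $X$ have prescribed, distinct images. So if $\ell(r)$ is small, then $F(\mathbb D\cap B(z_0,r))$ has small diameter. This proves equicontinuity.

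The inverses satisfy $\int|DF^{-1}|^2=\int K_F\le t\int W<\infty$. They are equicontinuous by the Courant–Lebesgue lemma and the same normalization. Thus uniform limits are homeomorphisms. Since $K$-quasiconformality passes to homeomorphic limits, they are locally quasiconformal and satisfy $K_F\le tW$ inside each cell. This proves compactness.

In particular, there is a least $t\ge2$ with $\mathcal F(X,t)\ne\emptyset$. Fix this $t$. As our aim is $t\lesssim H$, we may assume $t>2$. Fix $F\in\mathcal F(X,t)$, and put
$$f=F^{-1},\qquad \mu=f_{\bar\zeta}/f_\zeta,\qquad Y=h(X).$$

### Step 2. An extremal quadratic differential

*Claim. There is a nonzero quadratic differential $\phi\,d\zeta^2$ on the sphere, real along $\mathbb T$, holomorphic off $Y$ and with at most simple poles on $Y$, such that*
$$K_f=t\,W\circ f,\qquad \mu=-|\mu|\,\frac{\bar\phi}{|\phi|}\qquad\text{a.e. in }\mathbb D.\tag{6}$$

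The claim is invariant under a Möbius change of the variable $\zeta$. In this step we therefore let $\zeta$ range over the upper half-plane $\mathbb H$, with $Y=\{0,1,\infty,y_1,\dots,y_m\}$.

For $\nu$ in the open unit ball of $L^\infty(\mathbb H)$, let $\Phi^\nu$ be the quasiconformal self-map of $\mathbb H$ with Beltrami coefficient $\nu$ that fixes $0,1,\infty$. By the Ahlfors–Bers theorem ([AB], [Ah, Chapter V]), the map
$$\Pi(\nu)=(\Phi^\nu(y_j)-y_j)_{j=1}^m\in\mathbb R^m$$
is real-analytic. Its derivative at $0$ is
$$(\Pi'\nu)_j=-\frac2\pi\operatorname{Re}\int_{\mathbb H}\nu\phi_j,\qquad \phi_j(\zeta)=\frac{y_j(y_j-1)}{\zeta(\zeta-1)(\zeta-y_j)}.$$
The $\phi_j$ are linearly independent, so $\Pi'$ is onto.

Let $d$ be the hyperbolic distance in the unit disk, with $d(0,r)=\log\frac{1+r}{1-r}$. The composition formula for Beltrami coefficients gives
$$\log K_{\Phi^\nu\circ F}(f(\zeta))=d(\nu(\zeta),\mu(\zeta))\quad\text{a.e.}$$
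Put $R(\zeta)=\log(tW(f(\zeta)))\ge\log2$, and let $\Delta_\zeta=\{q:d(q,\mu(\zeta))\le R(\zeta)\}$. For a.e. $\zeta$, this is a Euclidean disk containing $0$. Define
$$\mathcal U=\{\nu:\ \|\nu\|_\infty<1,\ \operatorname{ess\,sup}\,(d(\nu,\mu)-R)<0\}.$$
This set is open and convex.

The closure of $\mathcal U$ contains every $\nu$ with $\|\nu\|_\infty<1$ and $\nu(\zeta)\in\Delta_\zeta$ a.e. Indeed, for $0<\varepsilon<\log2$, moving $\nu(\zeta)$ toward $\mu(\zeta)$ by hyperbolic distance $\min(\varepsilon,d(\nu(\zeta),\mu(\zeta)))$ produces an element of $\mathcal U$. In particular, $0\in\overline{\mathcal U}$.

If $\nu\in\mathcal U$ and $\Pi(\nu)=0$, then $\Phi^\nu\circ F\in\mathcal F(X,t')$ for some $2\le t'<t$. By minimality of $t$, the map $\Pi$ has no zero in $\mathcal U$.

Neither does $\Pi'$. Suppose that $\nu_0\in\mathcal U$ and $\Pi'\nu_0=0$. Since $\Pi'$ is onto, the implicit function theorem gives $\nu_s=s(\nu_0+o(1))$ with $\Pi(\nu_s)=0$. For small $s>0$, $\nu_s$ is a proper convex combination of a point of $\mathcal U$ and the point $0\in\overline{\mathcal U}$. So $\nu_s\in\mathcal U$, a contradiction.

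Thus $\Pi'\mathcal U$ is an open convex subset of $\mathbb R^m$ that omits $0$. A separating hyperplane gives a nonzero real combination $\phi$ of the $\phi_j$ such that
$$\operatorname{Re}\int\nu\phi\le0\qquad\text{for all }\nu\in\overline{\mathcal U}.$$
Let $q$ run over a countable dense subset of the unit disk. Apply this inequality to $\nu=q\mathbf 1_E$, where
$$E=\{\zeta:q\in\Delta_\zeta,\ \operatorname{Re}(q\phi(\zeta))>0\}.$$
Each such $E$ must be null. Therefore $\Delta_\zeta\subset\{q:\operatorname{Re}(q\phi(\zeta))\le0\}$ for a.e. $\zeta$.

Since $0\in\Delta_\zeta$, it follows that $0\in\partial\Delta_\zeta$ and that the inner normal there is $-\bar\phi/|\phi|$. The first fact says $d(0,\mu)=R$. The inner normal at $0$ also points toward $\mu(\zeta)$. This proves (6).

### Step 3. A length–area inequality

We return to the disk. Let $d_\phi$ be the path distance in $\overline{\mathbb D}$ for the metric $|\phi|^{1/2}|d\zeta|$. Since the poles are simple,
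$$d_\phi(\zeta,\zeta')\le C_\phi|\zeta-\zeta'|^{1/2},$$
and paths can be pushed off $Y$ at arbitrarily small cost.

Call a Borel function $\sigma\ge0$ on $\mathbb D$ *admissible* if
$$\int_\gamma\sigma\,|dz|\ge d_\phi(h(x),h(y))$$
for every locally rectifiable crosscut $\gamma$ of $\mathbb D$ with endpoints $x,y$.

*Claim. Every admissible $\sigma$ satisfies*
$$t\int_{\mathbb D}|\phi|\le\int_{\mathbb D}\frac{\sigma^2}W.\tag{7}$$

We use three classical facts [St, §§11, 14, 17].

* For a differential on the sphere with at most simple poles, a horizontal trajectory that does not run into a zero or a pole is closed or recurrent in both directions.
* In a simply connected domain where the differential is holomorphic, there is no closed geodesic, and two points are joined by at most one geodesic.
* On a surface where the differential is holomorphic, a closed trajectory has least length in its free homotopy class.

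Discard the finitely many horizontal trajectories that run into a zero of $\phi$ or a point of $Y$. No ray of a remaining trajectory can stay in $\mathbb D$. Otherwise it would close up or meet a short vertical arc twice, contrary to the second fact.

So the remaining trajectories meet $\mathbb D$ in crosscuts $\alpha$. Since $\phi\,d\zeta^2$ is real along $\mathbb T$, these crosscuts meet $\mathbb T$ orthogonally. Each $\alpha$, together with its reflection in $\mathbb T$, forms a closed trajectory. Up to a null set, $\mathbb D$ is thus a countable disjoint union of rectangles in natural coordinates $\int\sqrt\phi$, whose horizontal segments are these crosscuts.

Suppose that $\alpha$ joins the components $\Sigma$ and $\Sigma'$ of $\mathbb T\setminus Y$. Any path from $\Sigma$ to $\Sigma'$ in $\overline{\mathbb D}\setminus Y$ has a double that is freely homotopic in $\widehat{\mathbb C}\setminus Y$ to the double of $\alpha$. By the third fact,
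$$\int_\alpha|\phi|^{1/2}|d\zeta|\le d_\phi(\Sigma,\Sigma').$$

The maps $F|_{\mathbb T}$ and $h$ preserve orientation and agree on $X$. So $f(\alpha)$ has its endpoints in $h^{-1}(\Sigma)$ and $h^{-1}(\Sigma')$. Also, $f$ is locally absolutely continuous on almost every $\alpha$. Let $e$ be the Euclidean unit tangent vector of $\alpha$. For almost every $\alpha$, admissibility gives
$$\int_\alpha|\phi|^{1/2}|d\zeta|\le\int_\alpha(\sigma\circ f)\,|\partial_ef|\,|d\zeta|.$$
Integrating over the heights of the rectangles,
$$\int_{\mathbb D}|\phi|\le\int_{\mathbb D}(\sigma\circ f)\,|\partial_ef|\,|\phi|^{1/2}.$$

Since $\phi e^2>0$, (6) gives
$$|\partial_ef|^2=|f_\zeta|^2(1-|\mu|)^2=\frac{J_f}{t\,W\circ f}.$$
Cauchy–Schwarz and a change of variables now give (7).

### Step 4. Stretching cells along chains

We construct an admissible $\sigma$ such that
$$\int_{\mathbb D}\frac{\sigma^2}W\lesssim H\int_{\mathbb D}|\phi|.\tag{8}$$

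Put $a_J=|J|\max_{Q_J}|\phi|^{1/2}$. The mean value inequality on disks of radius $c|J|$ gives $\sum a_J^2\lesssim\int_{\mathbb D}|\phi|$.

For each $I$, choose $\xi_I\in h(I)$ and put $\zeta_I=(1-|h(I)|)\xi_I$. We claim that, for an absolute constant $C_1$,
$$d_\phi(\zeta_I,\zeta_{I'})\le C_1(b_I+b_{I'})\qquad\text{if }I\sim I'.\tag{9}$$
Assume $|h(I)|\le|h(I')|$, and choose $\xi\in h(I)\cap h(I')$. Join $\zeta_I$ to $\zeta_{I'}$ by three pieces: a circular arc over $h(I)$, a segment of the radius to $\xi$, and a circular arc over $h(I')$.

A point of the first two pieces has the form $(1-s)\xi'$, with $\xi'\in h(I)$ and $|h(I)|\le s\le|h(5I)|$. It lies in a cell $Q_J$ with $\xi'\in J$ and $s\le|J|<2s$, and this $J$ belongs to $\mathcal C(I)$. Likewise, the third piece is covered by cells of $\mathcal C(I')$. The path has Euclidean length $\lesssim|J|$ in each $Q_J$. This proves (9).

Now put
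$$\beta_I=\sum_{I'\sim I}b_{I'},\qquad U_I=\bigcup_{I'\sim I}Q_{I'},\qquad \sigma=\frac{C_1}c\sum_I\frac{\beta_I}{|I|}\mathbf 1_{U_I}.$$
The sets $U_I$ have bounded overlap, and $W\ge w_{I'}$ a.e. on $U_I$ whenever $I'\sim I$. Hence $\int\sigma^2/W\lesssim\sum b_I^2/w_I$, and (5) gives (8).

To check admissibility, let $\gamma$ be a crosscut from $x$ to $y$, and let $z_0\in\gamma\cap\mathbb D$. Given $z_k$, choose $I_k$ with $z_k\in Q_{I_k}$. Let $z_{k+1}$ be the first later point of $\gamma$ at distance $c|I_k|$ from $z_k$.

Then $I_{k+1}\sim I_k$, and the subarc from $z_k$ to $z_{k+1}$ lies in $U_{I_k}$. Its $\sigma$-length is therefore at least
$$C_1\beta_{I_k}\ge d_\phi(\zeta_{I_k},\zeta_{I_{k+1}}).$$
The step sizes are bounded below on compact subsets of $\mathbb D$. So $z_k\to y$, and hence $\zeta_{I_k}\to h(y)$. It follows that $\int_\gamma\sigma\,|dz|\ge d_\phi(\zeta_{I_0},h(y))$. Letting $z_0\to x$ proves admissibility.

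### Conclusion

By (7) and (8), $t\le C_2H$ for an absolute constant $C_2\ge2$. Let $X_n$ be the set of $2^n$-th roots of unity, $n\ge2$. The sets $\mathcal F(X_n,C_2H)$ are nonempty, compact and decreasing. Any map in their intersection is the required extension. This proves Proposition 8. ∎

## 5. Proofs of Theorems 2 and 3

*Proof of Theorem 3.* Clearly $\overline K_\omega\le K_\omega$. Proposition 7(b) gives $\mathcal H_\omega\le C(n_0)\overline K_\omega$, and $n_0=5$ for normalized $h$.

If $\mathcal H_\omega<\infty$, apply Proposition 8 with $w_I=\omega(n(I))$. Then $W\le9\omega(n(I))$ on $Q_I$, so $K_\omega\lesssim\mathcal H_\omega$. ∎

*Proof of Theorem 2.* Take $\omega(n)=n+1$. If $F$ is a David extension, Jensen's inequality gives
$$\operatorname{avg}_{Q_I}K_F\le\lambda^{-1}\log\operatorname{avg}_{Q_I}e^{\lambda K_F}\le C(n(I)+1).$$
So statement 1 implies $\overline K_\omega(h)<\infty$. By Theorem 3, this finiteness is equivalent to each of statements 2 and 3. Finally, the bound in statement 2 gives $e^{\lambda K_F}\in L^1(\mathbb D)$ whenever $\lambda C<1$. ∎

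## 6. Proof of Theorem 1

By Lemma 5 and Proposition 7(a), it remains to assume $E_p(h)<\infty$ and to construct a locally quasiconformal extension with
$$\int_{\mathbb D}K_F^p\le C_pE_p(h).\tag{10}$$

### Choosing the weights

**Lemma 9.** *For every $h$ there are weights $w_I\ge1$ that satisfy (5) with $H=50$, and*
$$\sum_I|I|^2w_I^p\le C_pE_p(h).$$
*If $h$ is bi-Lipschitz, these weights are bounded.*

*Proof.* For $J\in\mathcal D$, let $\mathcal R(J)=\{I:J\in\mathcal C(I)\}$. We need two facts.

*(i) The set $\mathcal R(J)$ has at most $30$ arcs in each generation.* If $I\in\mathcal R(J)$, the arc $h(5I)$ meets $J$ and has length at least $|J|/2$. So $|h(5I)\cap3J|\ge|J|/2$. Within one generation, the arcs $h(5I)$ cover all but finitely many points at most five times. This gives (i).

*(ii) The set $\mathcal R(J)$ is nonempty, and if $I_J$ is a longest member, then every member lies in $13I_J$.* Let $I'$ be a longest dyadic arc contained in $h^{-1}(J)$. Then $h^{-1}(J)\subset5I'$. Otherwise $h^{-1}(J)$ would contain three consecutive arcs of that generation, and hence a longer dyadic arc. It follows that $I'\in\mathcal R(J)$ and $|h^{-1}(J)|\le5|I_J|$. Every member of $\mathcal R(J)$ meets $h^{-1}(J)$, so (ii) follows.

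For $J\in\mathcal C(I)$, put $k(I,J)=n(I)-n(I_J)\ge0$. Define
$$w_I=\sum_{J\in\mathcal C(I)}(1+k(I,J))^2.$$
By Cauchy–Schwarz and (i),
$$\sum_I\frac{b_I^2}{w_I}\le\sum_Ja_J^2\sum_{I\in\mathcal R(J)}\frac1{(1+k(I,J))^2}\le30\cdot\frac{\pi^2}6\sum_Ja_J^2.$$
This proves (5) with $H=50$.

Let $N_{I,k}$ be the number of $J\in\mathcal C(I)$ with $k(I,J)=k$. For each such $J$, the arc $I_J$ has generation $n(I)-k$, and it satisfies $I\subset13I_J$ and $|J|\ge|h(I_J)|$. Since $\mathcal C(I)$ has at most three arcs in each generation,
$$N_{I,k}\le3\max\{L_{I'}:\ n(I')=n(I)-k,\ I\subset13I'\},$$
where an empty maximum is $0$. A given $I'$ occurs here for at most $13\cdot2^k$ arcs $I$, and each of them has $|I|^2=4^{-k}|I'|^2$. Therefore
$$\sum_I|I|^2N_{I,k}^p\le13\cdot3^p\,2^{-k}E_p(h).$$
We have $w_I=\sum_k(1+k)^2N_{I,k}$ and $\sum_k(1+k)^22^{-k/p}<\infty$. Minkowski's inequality gives the stated bound.

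If $h$ is bi-Lipschitz, then $|J|$ is comparable to $|I|$ for $J\in\mathcal C(I)$. So $N_I$ and $k(I,J)$ are bounded, and hence so is $w_I$. ∎

If $h$ is bi-Lipschitz, Proposition 8 applies to these weights with $\omega\equiv1$. Since $\int W^p\lesssim\sum|I|^2w_I^p$, we obtain a quasiconformal extension satisfying (10). The constant $C_p$ does not depend on the bi-Lipschitz constant.

We cannot simply pass to a limit, because homeomorphisms with bounded $\int K^p$ need not be equicontinuous. Instead we glue together infinitely many of these extensions.

### A building block

Let $\tau(x)=\min(x,1-x)$, and let $T$ be the triangle $\{(x,y):0\le x\le1,\ 0\le y\le\tau(x)\}$. For an increasing self-homeomorphism $u$ of $[0,1]$, define $E_p(u)$ as before, using dyadic intervals. Let $u_m$ be the piecewise linear interpolant of $u$ at the multiples of $2^{-m}$.

**Lemma 10.** *For every $u$ and $m$, there is a self-homeomorphism $G$ of $T$, quasiconformal in the interior, that equals $u_m$ on the base and the identity on the other two sides, and satisfies*
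$$\int_TK_G^p\le C_pE_p(u).$$

*Proof.* The terms of $E_p(u_m)$ and $E_p(u)$ agree up to generation $m$. For an interval $I$ of generation $m$, with $L_I=\log_2(2/|u(I)|)$, the descendants of $I$ contribute
$$|I|^2\sum_{k\ge1}2^{-k}(L_I+k)^p\le C_p|I|^2L_I^p$$
to $E_p(u_m)$. Thus $E_p(u_m)\le C_pE_p(u)$.

Fix an orientation-preserving bi-Lipschitz map $\Psi:T\to\overline{\mathbb D}$ with $\Psi(x,0)=e^{\pi ix}$. It conjugates the prescribed boundary map to a bi-Lipschitz circle map $\tilde h$. Since $E_p(u_m)\ge1$, we have $E_p(\tilde h)\le C_pE_p(u_m)$. Apply the bi-Lipschitz case of (10) to $\tilde h$, and conjugate back. ∎

### Gluing

After a rotation of the target, the lift satisfies $\eta(0)=0$. We work in the half-plane $y\ge0$, using the conformal coordinate $z=e^{2\pi i(x+iy)}$. All choices are made $1$-periodically.

Choose integers $0=m_0<m_1<\cdots$ such that
$$\sum_{n(I)\ge m_k}|I|^2L_I^p\le8^{-kp}E_p(h).\tag{11}$$
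Let $Z_k=2^{-m_k}\mathbb Z$, and let $\eta_k$ be the piecewise linear interpolant of $\eta$ at $Z_k$. Put
$$\tau_k(x)=2^{-k}\operatorname{dist}(x,Z_k),\qquad \tau_k^*(x)=2^{-k}\operatorname{dist}(x,\eta(Z_k)).$$
Then $\tau_{k+1}\le\tau_k/2$ and $\tau_{k+1}^*\le\tau_k^*/2$. Also $\tau_0=\tau_0^*$, and $\eta_0$ is the identity.

For a dyadic interval $I=[a,a+|I|]$ of generation $m_k$, put
$$P_I=\{(x,y):x\in I,\ \tau_{k+1}(x)\le y\le\tau_k(x)\},$$
$$P_I^*=\{(x,y):x\in\eta(I),\ \tau^*_{k+1}(x)\le y\le\tau^*_k(x)\}.$$

The function $\theta(x)=\operatorname{dist}(a+|I|x,Z_{k+1})/(2|I|)$ on $[0,1]$ is $\frac12$-Lipschitz and satisfies $0\le\theta\le\tau/2$. Define a homeomorphism $\Theta_I:T\to P_I$ by
$$\Theta_I(x,y)=\big(a+|I|x,\ 2^{-k}|I|\,V(x,y)\big),\qquad V(x,y)=y+\Big(1-\frac y{\tau(x)}\Big)\theta(x),$$
with $V=0$ at the two ends of the base. We have $|V_x|\le1$ and $\frac12\le V_y\le1$ a.e. Hence $\Theta_I$ is bi-Lipschitz, and
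$$K_{\Theta_I}\lesssim2^k,\qquad J_{\Theta_I}\le|I|^2.$$
It maps the base of $T$ onto the lower graph and the other two sides onto the upper graph. In the same way, using $\eta(I)$ and $\eta(Z_{k+1})$, we define $\Theta_I^*:T\to P_I^*$ with $K_{\Theta_I^*}\lesssim2^k$.

Let $u_I$ be $\eta|_I$, rescaled affinely to a self-map of $[0,1]$. Let $G_I$ be given by Lemma 10 for $u_I$ and $m=m_{k+1}-m_k$. Define
$$F=\Theta_I^*\circ G_I\circ\Theta_I^{-1}\ \text{ on }P_I,\qquad F=\mathrm{id}\ \text{ on }\{y\ge\tau_0(x)\},\qquad F=\eta\ \text{ on }\mathbb R.$$

*The map $F$ is a homeomorphism.* On the graph of $\tau_k$, the definitions from above and from below both give
$$F(x,\tau_k(x))=\big(\eta_k(x),\tau_k^*(\eta_k(x))\big).$$
The source pieces and the target pieces each form a locally finite tiling of the open half-plane, with polygonal boundaries. So $F$ is a locally quasiconformal self-homeomorphism of the open half-plane.

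For each $k$, $F$ is continuous on the closed set $\{y\ge\tau_k(x)\}$. Here we use that $\eta_k=\eta$ at the real points of this set, namely on $Z_k$. Below this graph, $F$ maps the triangle over each interval $I$ of generation $m_k$ onto the triangle over $\eta(I)$. Hence
$$|F(x,y)-\eta(x)|\le2\max_{I\in\mathcal D_{m_k}}|h(I)|\qquad\text{for }0\le y\le\tau_k(x).$$
The right side tends to $0$ as $k\to\infty$, so $F$ is continuous up to $\mathbb R$. It descends to a continuous bijection of $\overline{\mathbb D}$, hence to a homeomorphism. This homeomorphism is the identity near $0$ and equals $h$ on $\mathbb T$.

*The energy of $F$.* For $I$ of generation $m_k$,
$$|I|^2E_p(u_I)=\sum_{I'\subset I}|I'|^2\log_2^p\frac{2|h(I)|}{|h(I')|}\le\sum_{I'\subset I}|I'|^2L_{I'}^p,$$
where $I'$ runs over dyadic intervals. Therefore
$$\int_{P_I}K_F^p\le C_p4^{kp}|I|^2\int_TK_{G_I}^p\le C_p4^{kp}\sum_{I'\subset I}|I'|^2L_{I'}^p.$$
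Sum over the intervals $I$ in one period, and then over $k$. By (11), the total is at most $C_p\sum_k2^{-kp}E_p(h)$.

The coordinate map has Jacobian at most $4\pi^2$. The region where $F$ is the identity contributes at most $\pi\le\pi E_p(h)$ in the disk. This proves (10), and with it Theorem 1. ∎

## 7. Conformal maps, and an example

*Proof of Corollary 4.* Put $h=g_*^{-1}\circ g$ on $\mathbb T$, so that $|h(I)|=\mathrm{hm}(g(I))$. Let $\iota(z)=1/\bar z$.

Suppose that $f$ extends $g$ to the plane in one of the two classes. Then $F=\iota\circ g_*^{-1}\circ f\circ\iota$, with $F(0)=0$, is a self-homeomorphism of $\overline{\mathbb D}$ with boundary values $h$. It has finite distortion in $\mathbb A$, with the same type of integrability there. Proposition 7 gives the stated conditions; in case (b) we first apply Jensen's inequality as in Section 5.

Conversely, let $F$ be the locally quasiconformal extension of $h$ given by Theorem 1, or by statement 2 of Theorem 2. After postcomposing with a quasiconformal self-map of $\mathbb D$ that is the identity on $\mathbb T$, we may assume $F(0)=0$. Define $f=g$ on $\overline{\mathbb D}$, and $f=g_*\circ\iota\circ F\circ\iota$ outside.

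This is a homeomorphism of $\mathbb C$, and $K_f$ has the required local integrability. Off $\mathbb T$ we have $|Df|\le(K_f+J_f)/2$, which is integrable on bounded sets. Since $f$ is continuous across $\mathbb T$, it belongs to $W^{1,1}_{\rm loc}(\mathbb C)$. ∎

**Example.** There are circle homeomorphisms $h_1,h_2$ such that $h_2$ has a David extension and $h_1$ has none, although
$$\frac{|h_1(5I)|}{|h_1(I)|}\le C\,\frac{|h_2(5I)|}{|h_2(I)|}\qquad\text{for all }I\in\mathcal D.\tag{12}$$

Take lifts that are smooth with positive derivative off $\mathbb Z$, and are given near $0$ by
$$\eta^{(1)}(x)=\begin{cases}x,&x\le0,\\ x\,e^{-\log^{3/4}(1/x)},&x>0,\end{cases}\qquad\quad \eta^{(2)}(x)=\operatorname{sgn}(x)\,e^{-\log^2(1/|x|)}.$$
Choose $\eta^{(2)}$ odd and equal to the identity on $[\frac14,\frac12]$.

If $0\notin7I$, the left side of (12) is bounded. If $0\in7I$ and $n=n(I)$ is large, the ratio for $h_1$ is at most $e^{Cn^{3/4}}$, while the ratio for $h_2$ is at least $e^{n/C}$. So (12) holds.

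In the coordinate $w=x+iy$, the radial stretching $w\mapsto\eta^{(2)}(|w|)\,w/|w|$ has distortion $2\log(1/|w|)$ near $0$. Use it on the half-disk $|w|\le1/4$ and its integer translates, and use the identity elsewhere. This gives a David extension of $h_2$. Similar radial examples appear in [KO].

For $h_1$, put $I_n=[0,2^{-n}]$. For large $n$, we have $I_m\in\mathcal C(I_n)$ whenever $n\le m\le n+n^{3/4}$. Let $a_J=1$ if $J=I_m$ with $N\le m\le4N$, and let $a_J=0$ otherwise. The arcs $I_n$ with $N\le n\le2N$ contribute at least a constant times $N^{3/2}$ to the left side of (1), whereas $\sum a_J^2=3N+1$. So (1) fails, and $h_1$ has no David extension.
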